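\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\hT}{\widehat T}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\noindent{\Large\textbf{Hartshorne's conjecture for varieties with a torus action}}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

All varieties are defined over $\C$. We consider smooth irreducible closed subvarieties $X$ of $\PP^N$, of dimension $n$ and codimension $c=N-n$. \textsc{Hartshorne} conjectured in~\cite{Ha} that $X$ is a complete intersection whenever $n>2N/3$, \emph{i.e.} $n\geq 2c+1$. This bound cannot be lowered: the Grassmannian of lines of $\PP^4$ in $\PP^9$ and the ten-dimensional spinor variety in $\PP^{15}$ both have $n=2c$.

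In the range of the conjecture, $X$ has the cohomology of $\PP^N$ in low degrees, by \textsc{Barth} and \textsc{Larsen}~\cite{Ba,La}, and it is linearly normal, by \textsc{Zak}~\cite{Za}. The conjecture itself is known under further assumptions. \textsc{Faltings}~\cite{Fa} treated varieties defined by few equations, and \textsc{Bertram}, \textsc{Ein} and \textsc{Lazarsfeld}~\cite{BEL} varieties defined by equations of small degree; for varieties of small degree, \emph{see}~\cite{Deg}. \textsc{Ballico} and \textsc{Chiantini}~\cite{BC} settled the case of Fano varieties of codimension $2$. \textsc{Ionescu} and \textsc{Russo}~\cite{IR1} proved the conjecture for varieties cut out by quadrics, which include the flag varieties, and studied Fano varieties of high index in~\cite{IR3}. The related splitting problem for vector bundles with a torus action was considered by \textsc{Ilten} and \textsc{S\"u\ss}~\cite{IS}.

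Here we are concerned with varieties that have symmetries. A smooth complete intersection of dimension at least $3$ with infinite automorphism group is linear or a quadric (\emph{see}~\cite{Be}). So the conjecture predicts that no other variety with $n\geq 2c+1$ carries an action of $\C^*$. Our aim is to prove this prediction. The result holds in the whole conjectured range, with no assumption on the fixed points, the degree or the equations of $X$. To our knowledge, for $c\geq3$ it is new even for spherical varieties. For actions of the additive group our result is weaker: we need $n\geq 3c-2$.

The focus on torus fixed points and their weights is suggested by the classification of two-orbit varieties by \textsc{Cupit-Foutou}~\cite{CF}. There, the variety is embedded equivariantly in $\PP(V)$ and one follows closures of small orbits from one torus fixed point to another. A configuration is ruled out when the weights it requires do not fit in the convex hull of the support. Similar constraints appear here for the weights of the normal bundle.

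The proof has three steps. First, comparing the two extreme fixed points shows that $X$ is a Fano variety of index at least $n+1-c$, and that equality holds only for quadrics. Secondly, we show that if the index is larger, any two points of $X$ are joined by a chain of two lines along which the normal bundle behaves badly. This step uses no group action; it starts from the way \textsc{Faltings}' argument is applied to the variety of lines in~\cite{IR1}. Finally, we prove that an invariant bad line issued from an extreme fixed point covers less than half of the interval of weights. Hence two such lines cannot join the two ends.

\section{Notation and main results}
\label{notation}

\begin{theorem}
\label{main}
Let $X\subset\PP^N$ be a smooth irreducible closed subvariety of dimension $n>2N/3$. If $\C^*$ acts non-trivially on $X$, then $X$ is a linear subspace or a quadric hypersurface in a linear subspace. In particular, $X$ is a complete intersection.
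\end{theorem}

The two homogeneous varieties of the introduction show that the bound is optimal. A connected reductive group is generated by its tori, so we get:

\begin{corollary}
Hartshorne's conjecture holds for all varieties on which a connected reductive group acts non-trivially, for instance for spherical varieties and two-orbit varieties. The identity component of the automorphism group of any counterexample is unipotent.
\end{corollary}

\begin{theorem}
\label{additive}
Let $X\subset\PP^N$ be a smooth irreducible closed subvariety of dimension $n$ and codimension $c$, with $n\geq\max(2c+1,3c-2)$. If $\Aut(X)$ is infinite, then $X$ is a linear subspace or a quadric hypersurface in a linear subspace.
\end{theorem}

We do not know whether the additive group can act non-trivially on other varieties with $2c+1\leq n\leq 3c-3$.

Replacing $\PP^N$ by the span of $X$, we assume from now on that $X\subset\PP(V)=\PP^{n+c}$ is non-degenerate, with
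$$c\geq 1\qquad\text{and}\qquad n\geq 2c+1 .$$
A point of $\PP(V)$ and a vector representing it are denoted by the same letter. Let $\hT_z\subset V$ be the affine tangent space of $X$ at $z$, and let
$$E=\mathcal N_{X/\PP(V)}(-1),\qquad E_z=V/\hT_z .$$
Each $u\in V$ defines a section $s_u$ of $E$, and these sections generate $E$. The zero scheme of $s_u$ is denoted by $\Omega_u$; its points are the $z\in X$ such that $u\in\hT_z$.

We shall use the following results.

\begin{theorem}[\cite{Ba,La}]
\label{barth}
If $Y\subset\PP^k$ is smooth and irreducible of dimension $d$, the restriction $H^i(\PP^k,\mathbb Z)\to H^i(Y,\mathbb Z)$ is bijective for $i\leq 2d-k$.
\end{theorem}

\begin{theorem}[\cite{Za}]
\label{zak}
{\rm(i)} The locus where a hyperplane is tangent to $X$ has dimension at most $c-1$.

{\rm(ii)} If $D\subset X$ is closed and irreducible of dimension at least $c$, then $D$ meets $\Omega_x$ for every $x\in X$.

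{\rm(iii)} $X$ is linearly normal.
\end{theorem}

Assertion (ii) comes from~\cite[I, Theorem 1.4]{Za}: the union of the tangent spaces of $X$ along $D$ is equal to the join of $D$ and $X$, unless this join has dimension $\dim D+n+1$.

By these theorems, the Picard group of $X$ is generated by $\OO(1)$, and $\Aut(X)$ is a closed subgroup of $PGL(V)$. We define integers $e$ and $r$ by
$$\det E=\OO(e),\qquad r=c-e .$$
Then $-K_X=\OO(n+1-e)$.

\begin{definition}
A line $\ell\subset X$ is \emph{jumping} if $H^0(\ell,E(-2)|_\ell)\neq0$, and \emph{regular} otherwise. A pair $(x,z)\in X\times X$ is \emph{regular} if $x\neq z$ and the line $xz$ is a regular line of $X$. We let $B$ be the set of pairs $(x,z)$ which satisfy $x\in\hT_z$ and are not regular, and $B_x\subset\Omega_x$ its fibre over $x$.
\end{definition}

Note that $x\in B_x$, and that $B_x$ contains all jumping lines through $x$.

\section{General properties}

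Let $z\in X$ and choose a decomposition $V=\C z\oplus T\oplus N$ with $\hT_z=\C z\oplus T$. Near $z$, the variety $X$ consists of the points $z+u+f(u)$, where $f$ is a holomorphic germ from $T$ to $N$ vanishing to order at least $2$. We call this a \emph{chart at $z$}. Identifying $E$ with $N$, we have
\begin{equation}
\label{chart}
s_w\bigl(z+u+f(u)\bigr)=-\partial_wf(u)\qquad\text{for } w\in T .
\end{equation}

\begin{lemma}
\label{tangent}
Let $x\neq z$ be two points of a line $\ell\subset X$. The affine Zariski tangent space of $\Omega_x$ at $z$ is the set of $u\in V$ such that $s_u|_\ell$ vanishes to order at least $2$ at $z$. If $\ell$ is regular, it is the set of $u$ such that $s_u|_\ell=0$; in particular, it lies in $\hT_x$.
\end{lemma}

\begin{proof}
Take a chart at $z$ with $x\in T$. For $u\in T$, the derivative of $s_x$ in the direction $u$ and the derivative of $s_u$ in the direction $x$ are both $-d^2f(0)(x,u)$, by~\eqref{chart}. Since $s_z|_\ell=0$, the lemma follows.
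\end{proof}

The next statement is a form of a theorem of \textsc{Sato}.

\begin{lemma}
\label{sato}
Let $W\subsetneq\PP^a\times\PP^b$ be a non-empty subvariety which is, over each factor, the projectivization of a subbundle of the trivial bundle. Then $a=b\geq1$, and $W$ is either the graph of an isomorphism or a divisor of bidegree $(1,1)$.
\end{lemma}

\begin{proof}
A non-constant morphism from a projective space is finite. So if one projection is bijective, the other one is too. Otherwise $W$ has two projective bundle structures over $\PP^a$ and $\PP^b$. By~\cite{Sa}, such a variety is either $\PP^a\times\PP^b$ or, with $a=b$, the projectivized tangent bundle of $\PP^a$. Hence $W$ is a divisor, and its fibres are hyperplanes.
\end{proof}

For the rest of this section, and in sections~\ref{typeI} and~\ref{typeII}, the group $\C^*$ acts non-trivially on $X$. We lift the action to $V$ and write $V=\bigoplus V_a$. Allowing rational weights, we translate and rescale so that the convex hull of the weights is $[-1,1]$. The notation $V_{>0}$, $V_{\leq0}$, etc.\ has the obvious meaning. The \emph{weight} of a fixed point $z$ is the number $a$ such that $z\in\PP(V_a)$. We put
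$$Y_\pm=X\cap\PP(V_{\pm1}).$$
These sets are non-empty, because they contain the two limits of a general orbit. Every statement below has a \emph{mirror image}, obtained by reversing the action.

At a fixed point $z$ of weight $a$, the weights of $E_z$ are weights of $V$, so they lie in $[-1,1]$. We always choose the chart at $z$ to be graded. By equivariance, a monomial in variables of weights $a_1,\dots,a_k$ can occur in the component of $f$ of weight $b$ only if
\begin{equation}
\label{weights}
b-a=(a_1-a)+\dots+(a_k-a).
\end{equation}

Consider also a line joining fixed points of weights $a<a'$, and an equivariant line bundle of degree $d$ on it, of weight $b$ at the first point. Its weight at the second point is $b-d(a'-a)$. A weight section vanishing to order $k$ at the first point has weight $b-k(a'-a)$.

\begin{lemma}
\label{lines}
{\rm(i)} Let $z$ be a fixed point of weight $a>-1$ and let $0\neq y\in\hT_z\cap V_{-1}$. Then the line $yz$ is contained in $X$.

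{\rm(ii)} If a jumping line joins fixed points of weights $a<a'$, then $a'-a\leq1$. In case of equality, $E$ has on this line an invariant subbundle $\OO(2)$, of weight $1$ at the first point and $-1$ at the second.
\end{lemma}

\begin{proof}
(i) By~\eqref{weights}, a term of degree $k\geq2$ of $f(\sigma y)$ would have weight $a-k(1+a)<-1$. So $f(\sigma y)=0$.

(ii) A non-zero weight section of $E(-2)$ generates an invariant subbundle of $E$ of degree $d\geq2$. Its two weights lie in $[-1,1]$ and differ by $d(a'-a)$.
\end{proof}

\begin{proposition}
\label{index}
We have $e\leq c$. In case of equality, $E$ has only the weight $1$ at the points of $Y_-$, and only the weight $-1$ at the points of $Y_+$.
\end{proposition}

\begin{proof}
The equivariant bundles $\det E$ and $\OO(e)$ differ by a character. So for $y\in Y_-$ and $y'\in Y_+$, the sum of the $c$ weights of $E_y$ exceeds the sum of those of $E_{y'}$ by $2e$. All these weights lie in $[-1,1]$.
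\end{proof}

\begin{definition}
We say that $X$ is \emph{of type~I} if $e=c$, and \emph{of type~II} if $e<c$.
\end{definition}

\section{Varieties of type I}
\label{typeI}

\begin{proposition}
\label{propI}
If $X$ is of type~I, then $X$ is a quadric.
\end{proposition}

\begin{proof}
The set $Y_-$ is a union of components of the fixed locus. Hence it is smooth, with affine tangent space $\hT_y\cap V_{-1}$ at $y$. This space is $V_{-1}$ by Proposition~\ref{index}. So $Y_-=\PP(V_{-1})$, and likewise $Y_+=\PP(V_1)$. The bundle $E|_{Y_-}$ is the quotient of the trivial bundle $V_1$ by the subbundle with fibres $\hT_y\cap V_1$.

Let $W\subset Y_-\times Y_+$ be the set of pairs joined by a line of $X$. By Lemma~\ref{lines}-(i) and its mirror image, the fibres of $W$ are the spaces $\PP(\hT_y\cap V_1)$ and $\PP(\hT_{y'}\cap V_{-1})$, which have codimension $c$.

If $W$ is empty, then $\dim V_{-1}=\dim V_1=c$ and $E|_{Y_-}$ is trivial. Its determinant is $\OO(c)$, so $Y_-$ is a point and $c=1$. Otherwise we apply Lemma~\ref{sato}. If $W$ is a divisor, then $c=1$. If $W$ is a graph, then $E|_{Y_-}$ is the twisted tangent bundle $T_{Y_-}(-1)$, which has degree $1$, so $e=1$. In all cases $c=e=1$, and $X$ is a hypersurface of degree $e+1=2$.
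\end{proof}

\section{Chains of jumping lines}
\label{chains}

\subsection{Statement}

No group action is used in this section. We only assume that $e<c$, \emph{i.e.} $r\geq1$.

\begin{proposition}
\label{chain}
The set $B$ is closed in $X\times X$, and $B_x\cap B_{x'}\neq\emptyset$ for all $x,x'\in X$.
\end{proposition}

\subsection{Lines through a general point}

By \textsc{Mori}~\cite{Mo}, every point of $X$ lies on a rational curve of anticanonical degree at most $n+1$. Since $n+1-e>(n+1)/2$, this curve is a line. Let $x$ be a general point. All lines through $x$ are free, so they form a smooth subvariety $L\subset\PP(T_xX)=\PP^{n-1}$ of pure dimension $n-1-e$ (\emph{see}~\cite{Hw,IR1}). As $2\dim L\geq n-1$, the variety $L$ is irreducible. Let $h$ be its hyperplane class. The inequality $n\geq 2c+1$ and Theorem~\ref{barth} give
\begin{equation}
\label{barthL}
\dim L\geq c\qquad\text{and}\qquad H^{2k}(L,\Q)=\Q h^k\quad\text{for } k\leq r .
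\end{equation}
We denote by $C_x\subset X$ the cone swept out by these lines. It has codimension $e$ in $X$ and is smooth away from $x$.

For $\ell\in L$ we have $H^0(\ell,E^*(-x))=0$, whence an exact sequence
$$0\to H^0(\ell,E^*)\to E_x^*\to H^1(\ell,E^*(-x))\to H^1(\ell,E^*)\to 0 .$$
The spaces $H^1(\ell,E^*(-x))$ form a vector bundle $M$ of rank $e$ on $L$, and the middle arrows form a morphism
$$\varphi:E_x^*\otimes\OO_L\longrightarrow M .$$
The kernel of $\varphi_\ell$ consists of the linear forms whose hyperplane is tangent to $X$ all along $\ell$. By Serre duality, $\varphi_\ell$ is surjective if and only if $\ell$ is regular. So the set $J\subset L$ of jumping lines is the degeneracy locus of $\varphi$. Each of its components has codimension at most $r+1$.

\begin{lemma}
\label{bound}
We have $n\leq 2e+c-1$ and $2r+4\leq n-c$.
\end{lemma}

\begin{proof}
The pairs $(\ell,H)\in L\times\PP(E_x^*)$ such that $\varphi_\ell(H)=0$ form the zero locus $\Gamma$ of a section of a bundle of rank $e$. It is non-empty since $e<c$. Hence $\dim\Gamma\geq(n-1-2e)+(c-1)$, and some fibre of $\Gamma\to\PP(E_x^*)$ has dimension at least $n-1-2e$. The corresponding hyperplane is tangent along a cone of dimension at least $n-2e$. Theorem~\ref{zak}-(i) yields $n-2e\leq c-1$, that is, $2r\leq 3c-n-1$.

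This implies the second inequality, except if $n=2c+1$ and $2r=c-2$. In that case $c$ is even, $c\geq4$ and $n-2e=c-1$. The map $\Gamma\to\PP(E_x^*)$ must be surjective, since otherwise the count above would contradict Theorem~\ref{zak}-(i). So every hyperplane tangent at $x$ is tangent along a variety of dimension $c-1$. In other words, the dual defect of $X$ is $c-1$.

By~\cite{IR2}, the dual defect of a smooth variety which is not a scroll is at most $(n+2)/3$, with equality only for the ten-dimensional spinor variety. As $X$ has Picard number one and $n$ is odd, we get $c<6$. Thus $c=4$, $n=9$ and $e=3$. Then $X$ is a prime Fano variety of index $n-2$ with $h^0(\OO(1))=14$, so of genus $6$. By \textsc{Mukai}~\cite{Mu}, such varieties have dimension at most $6$, a contradiction.
\end{proof}

\begin{lemma}
\label{meets}
The set $J$ is non-empty and meets every closed subvariety of $L$ of dimension at least $r+1$.
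\end{lemma}

\begin{proof}
Suppose that $J$ is empty; we argue as in~\cite{Fa}. The kernel $K$ of $\varphi$ is a bundle of rank $r$. By~\eqref{barthL}, its total Chern class is $k(h)$, where $k$ is a polynomial of degree at most $r$. So $c(M)=k(h)^{-1}$ is equal to $m(h)$, for a polynomial $m$ of degree at most $e$. We have $k(h)m(h)=1$ and $\deg(km)\leq c\leq\dim L$. Hence $km=1$ as polynomials, and $c_1(K)=0$. A subbundle of a trivial bundle with zero first Chern class is constant. So some hyperplane is tangent to $X$ along $C_x$. As $\dim C_x=n-e>c-1$, this contradicts Theorem~\ref{zak}-(i).

It now suffices to find a non-zero effective cycle supported on $J$, of codimension $k\leq r+1$, whose class lies in $\Q h^k$. If $J$ has a component of codimension at most $r$, this follows from~\eqref{barthL}. Otherwise $J$ has pure codimension $r+1$. By Porteous' formula~\cite[Theorem 14.4]{Fu}, it then supports such a cycle whose class is a polynomial in $\ch_1(M),\dots,\ch_{r+1}(M)$. So we only have to check that $\ch_j(M)\in\Q h^j$ for $j\leq r+1$.

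Let $\pi:\mathcal L\to L$ be the universal line and $\eta$ the pull-back to $\mathcal L$ of the hyperplane class of $X$. The section of $\pi$ contracted to $x$ has class $\eta-h$, the relative tangent bundle has class $2\eta-h$, and $\eta^2=\eta h$. By Lemma~\ref{bound} and Theorem~\ref{barth}, the pull-back of $\ch_i(E)$ lies in $\Q\eta^i$ for $i\leq r+2$. The Grothendieck--Riemann--Roch formula for $\pi$ expresses $\ch_j(M)$ in terms of $\eta$, $h$ and the $\ch_i(E)$ with $i\leq j+1$. This gives the assertion.
\end{proof}

\subsection{Proof of Proposition~\ref{chain}}

\begin{lemma}
\label{closed}
The set $B$ is closed.
\end{lemma}

\begin{proof}
The set $B$ is constructible and the condition $x\in\hT_z$ is closed. So if the lemma fails, there is a holomorphic arc $(x_t,z_t)$ which lies in $B$ for $t\neq0$, with $(x_0,z_0)$ regular. Let $\ell_t$ be the line $x_tz_t$. If all the $\ell_t$ lie in $X$, they are jumping for $t\neq0$, and so is $\ell_0$ by semicontinuity.

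Otherwise, pull back the ideal $\mathcal I_X$ to the ruled surface formed by the $\ell_t$. We obtain $t^k\mathcal J$, where $k\geq1$ and the ideal $\mathcal J$ does not vanish identically on $\ell_0$. The line $\ell_t$ is tangent to $X$ at $z_t$ and passes through $x_t$. Hence $\mathcal J$ is contained in the ideal of the relative divisor $x_t+2z_t$. The map $g\mapsto(t^{-k}g)|_{\ell_0}$ is therefore a non-zero morphism $\mathcal I_X\otimes\OO_{\ell_0}\to\OO_{\ell_0}(-3)$, \emph{i.e.} a non-zero section of $E(-2)|_{\ell_0}$. Again $\ell_0$ is jumping, a contradiction.
\end{proof}

The next proof is the usual argument on distinguished varieties (\emph{see}~\cite[Chapter 6]{Fu}).

\begin{lemma}
\label{big}
For $x$ general, $\dim B_x\geq n-c$.
\end{lemma}

\begin{proof}
Let $z\neq x$ be a point of a line $\ell\in L$. Since $\ell$ is free, $H^1(\ell,\mathcal N_{\ell/X}(-1))=0$. So the map $V\to H^0(\ell,E)$ is surjective, and its kernel has dimension $n+1-e$. This kernel is the affine tangent space of $C_x$ at $z$, because the latter has the same dimension and is constant along $\ell\setminus\{x\}$. By Lemma~\ref{tangent}, the inclusion $T_zC_x\subset T_z\Omega_x$ is an equality if $\ell$ is regular, and is strict if $\ell$ is jumping. In particular, the ideals $\mathcal I$ of $\Omega_x$ and $\mathcal I'$ of $C_x$ agree near each point of $\Omega_x\setminus B_x$.

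Let $X'\to X$ be the normalized blow-up of $\mathcal I$ and write $\mathcal I\OO_{X'}=\OO(-F)$. As $\mathcal I$ is a quotient of $E^*$, the fibres of $X'\to X$ have dimension at most $c-1$. So the image of each component of $F$ has dimension at least $n-c$.

Suppose that $\dim B_x<n-c$. Then $\mathcal I=\mathcal I'$ at the generic point of each of these images. Since $X'$ is normal, we get $\mathcal I'\OO_{X'}\subset\OO(-F)$. Consequently, along any arc of $X$ not contained in $\Omega_x$, the order of $\mathcal I'$ is at least that of $\mathcal I$.

By Lemma~\ref{meets}, we can choose $z\neq x$ on a jumping line through $x$. Take such an arc through $z$, with tangent vector in $T_z\Omega_x\setminus T_zC_x$. Along it, $\mathcal I'$ has order $1$ and $\mathcal I$ has order at least $2$. This is absurd.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{chain}]
Since $B$ is closed, we may assume that $x$ and $x'$ are general. Suppose that $B_x\cap B_{x'}=\emptyset$, and let $D$ be a component of $B_x$ of dimension at least $n-c$. By Theorem~\ref{zak}-(ii), $D$ meets $\Omega_{x'}$. As $D$ avoids $B_{x'}$, it meets the cone $C_{x'}$ but does not contain its vertex. Moreover
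$$\dim(D\cap C_{x'})\geq n-c-e\geq r+1 .$$
The projection from $x'$ is finite on $D\cap C_{x'}$. By Lemma~\ref{meets}, applied at $x'$, its image contains a jumping line. This line meets $D$ and lies in $B_{x'}$, a contradiction.
\end{proof}

\section{Varieties of type II}
\label{typeII}

We return to the action of $\C^*$ and suppose that $X$ is of type~II. We shall reach a contradiction.

\begin{lemma}
\label{half}
Let $y\in Y_-$. Then $B_y\subset\PP(V_{\leq0})$. Moreover $B_y\subset\PP(V_{<0})$, unless a jumping line joins $y$ to a fixed point of weight $0$.
\end{lemma}

\begin{proof}
The set $B_y$ is closed and invariant. So, along with any point, it contains the component of highest weight of this point, which is a fixed point $z$. If $z$ has weight $a\geq0$, the line $yz$ lies in $X$ by Lemma~\ref{lines}-(i). It is then jumping, by definition of $B$. Lemma~\ref{lines}-(ii) gives $a=0$.
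\end{proof}

\begin{proposition}
\label{middle}
No jumping line joins a point of $Y_-$ or of $Y_+$ to a fixed point of weight $0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $y\in Y_-$ and $y'\in Y_+$. By Lemma~\ref{half}, its mirror image and Proposition~\ref{middle}, we have $B_y\subset\PP(V_{<0})$ and $B_{y'}\subset\PP(V_{>0})$. This contradicts Proposition~\ref{chain}. So $X$ is of type~I, and Proposition~\ref{propI} applies.
\end{proof}

It remains to prove Proposition~\ref{middle}. Fix a point $z\in X\cap\PP(V_0)$ and a graded chart $V=\C z\oplus T\oplus N$ at $z$. By~\eqref{weights}, the map $f$ preserves the weights. We put
$$q(u,w)=d^2f(0)(u,w),\qquad \kappa(u,w)=\tfrac12\,d^3f(0)(u,u,w).$$
For $y\in T_{-1}$ and $v\in T_1$, we have $q(y,v)\in N_0$ and $\kappa(y,v)\in N_{-1}$.

\begin{lemma}
\label{local}
Let $0\neq y\in T_{-1}$, so that the line $\ell=yz$ lies in $X$. Put $S=\hT_y\cap V_{>0}$.

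{\rm(i)} The weight spaces of $S$ are $S_j=\{w\in T_j: q(y,w)=0\}$ for $0<j<1$, and $S_1=\{v\in T_1: q(y,v)=0,\ \kappa(y,v)=0\}$.

{\rm(ii)} The linear space $\PP(\C y\oplus\C z\oplus S)$ is contained in $X$.

{\rm(iii)} If $\ell$ is jumping, there exists $v\in T_1\setminus S_1$ such that $q(y,v)=0$.
\end{lemma}

\begin{proof}
A section of $E|_\ell$ of weight $j>0$ which vanishes at $y$ is zero. Indeed, it would otherwise generate a subbundle of weight at least $j+1$ at $y$. So a vector $w\in V_j$, with $j>0$, lies in $\hT_y$ if and only if $s_w|_\ell=0$. This forces $w\in T_j$. For $w\in T_j$, formula~\eqref{chart} gives
$$s_w(z+\sigma y)=-\sigma\,q(y,w)-\sigma^2\kappa(y,w),$$
because the coefficient of $\sigma^k$ has weight $j-k$. For the same reason, the last term is zero if $j<1$. This proves (i).

For (ii), use a chart at $y$. Relative to $y$, the vector $z$ has weight $1$, the weights of $S$ are greater than $1$, and the normal weights are at most $2$. By~\eqref{weights}, the only monomial that can occur on $\C z\oplus S$ is the square of the $z$-coordinate. It does not occur, since $\ell\subset X$.

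For (iii), consider the subbundle $\OO(2)$ of Lemma~\ref{lines}-(ii). It has a section $s$ of weight $1$, which is non-zero at $y$ and vanishes to order $2$ at $z$. Choose $v\in V_1$ with $s_v(y)=s(y)$. The section $s_v|_\ell-s$ has weight $1$ and vanishes at $y$, so it is zero. Hence $v\in T_1$, $q(y,v)=0$ and $v\notin\hT_y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{middle}]
The spaces $\PP(T_{-1})$ and $\PP(T_1)$ are contained in $Y_-$ and $Y_+$. Let $W\subset\PP(T_{-1})\times\PP(T_1)$ be the set of pairs joined by a line of $X$. By Lemmas~\ref{lines}-(i) and~\ref{local}-(i) and their mirror images, the fibres of $W$ are the spaces $\PP(\hT_y\cap V_1)$ and $\PP(\hT_v\cap V_{-1})$. The spaces $\hT_y\cap V_1$ are weight spaces of an equivariant bundle on a connected set of fixed points. So they form a subbundle, whose rank we call $t_+$. Likewise the $\hT_v\cap V_{-1}$ form a subbundle, of rank $t_-$.

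Suppose that a jumping line joins $z$ to $Y_-$ or to $Y_+$. By Lemma~\ref{local}-(iii) or its mirror image, there is a pair
\begin{equation}
\label{critical}
(y,v)\in\PP(T_{-1})\times\PP(T_1)\qquad\text{with}\qquad q(y,v)=0,\quad (y,v)\notin W .
\end{equation}
This condition is its own mirror image. So each of the three claims below also holds with the signs exchanged. We set
\begin{gather*}
p_\pm=\dim T_{\pm1},\qquad \nu_\pm=\sum_{0<j<1}\dim T_{\pm j},\\
\alpha_\pm=\dim N_{\pm1},\qquad \beta=\sum_{0<|j|<1}\dim N_j .
\end{gather*}
Thus $c=\alpha_++\alpha_-+\beta+\dim N_0$. By Lemma~\ref{local}-(i) we have $\kappa(y,v)\neq0$. Hence $\alpha_-\geq1$, and by symmetry $\alpha_+\geq1$.

\begin{claim}
$n-\nu_+-2p_+\leq c-1$.
\end{claim}

Let $H$ be a non-zero linear form on $N_1$, extended by zero to the other summands of $V$. The function $F=H\circ f$ has weight $1$. The corresponding hyperplane is tangent at $z+u+f(u)$ if and only if $F$ and $dF$ vanish at $u$. Now $F$ vanishes identically on $T_{\leq0}$, and so does $\partial_wF$ for $w\in T_j$ with $j<1$, because these functions have positive weight. So the contact locus contains the germ defined in $T_{\leq0}$ by the $p_+$ remaining derivatives, which vanish at the origin. As $\dim T_{\leq0}=n-\nu_+-p_+$, the claim follows from Theorem~\ref{zak}-(i).

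\begin{claim}
$\nu_++t_++1\leq\alpha_++\beta$.
\end{claim}

Let $S=\hT_y\cap V_{>0}$. It is contained in $T_{>0}$, and $v\notin S$. The restrictions of $f$ and of its derivatives to $T_{>0}$ are polynomial, and by equivariance the chart and formula~\eqref{chart} are valid on all of $T_{>0}$. Consider the polynomial map
$$G(w,\sigma)=\partial_yf(w+\sigma v),\qquad w\in S,\ \sigma\in\C .$$
It vanishes exactly when the point $x=z+w+\sigma v+f(w+\sigma v)$ lies in $\Omega_y$. By Lemma~\ref{local}-(ii) we have $G(w,0)=0$, so we can write $G=\sigma g$. The component of $g$ in $N_b$ is homogeneous of weight $b$, where $\sigma$ has weight $1$. It is therefore zero for $b<0$. For $b=0$ it is the constant $q(y,v)$, which is zero too. So $g$ maps $S\oplus\C$ to $N_{>0}$, and $g(0,0)=0$.

Let us show that $g$ has no other zero. If $(w,\sigma)$ is one, the point $x$ lies in $\Omega_y$ but not in $\PP(V_{\leq0})$. By the first assertion of Lemma~\ref{half}, the pair $(y,x)$ is regular. In particular $x\in\hT_y$. The part of $x$ of positive weight then lies in $S$, which gives $\sigma=0$. Now $\partial_\sigma G(w,0)=g(w,0)=0$. This means that the vector $v+\partial_vf(w)$ is tangent to $\Omega_y$ at $x$. This vector is equal to $v$, as $\partial_vf(w)$ involves only weights greater than $1$. Lemma~\ref{tangent} yields $v\in\hT_y$, contrary to~\eqref{critical}.

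The origin being an isolated zero of $g$, we get $\dim S+1\leq\dim N_{>0}$. On the other hand, for $0<j<1$ the space $S_j$ is the kernel of a linear map $T_j\to N_{j-1}$. So
$$\dim S\geq t_++\nu_+-\sum_{-1<j<0}\dim N_j ,$$
and the claim follows.

\begin{claim}
$p_++p_--\dim N_0\leq\alpha_-+t_++1$.
\end{claim}

Let $\mathcal Q$ be the quotient of the trivial bundle $T_1$ on $\PP(T_{-1})$ by the subbundle of rank $t_+$ described above. If $W$ is empty, $\mathcal Q$ is trivial. Otherwise Lemma~\ref{sato} applies, by~\eqref{critical}, and $\mathcal Q$ is either $T_{\PP(T_{-1})}(-1)$ or $\OO(1)$. In all three cases $\mathcal Q^*(2)$ is ample.

Let $P$ be the bundle of lines in $\mathcal Q$. It has dimension $p_++p_--t_+-2$. Denote by $\xi$ the dual of its tautological line bundle, so that $\xi(2)$ is ample. The components of $q$ define $\dim N_0$ sections of $\xi(1)$, and those of $\kappa$ define $\alpha_-$ sections of $\xi(2)$. The common zero locus $\Xi$ of the former is non-empty by~\eqref{critical}, so
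$$\dim\Xi\geq p_++p_--t_+-2-\dim N_0 .$$
By Lemma~\ref{local}-(i), the latter have no common zero on $\Xi$. Since $\xi(2)$ is ample, $\dim\Xi\leq\alpha_--1$. This proves the claim.

\medskip
We can now conclude. The first two claims give
$$2p_+\geq n-c+2-\beta-\alpha_++t_+ .$$
Add the mirror inequality, and subtract $2\dim N_0=2(c-\beta-\alpha_+-\alpha_-)$. We obtain
$$2(p_++p_--\dim N_0)\geq 2(n-2c+2)+\alpha_++\alpha_-+t_++t_- .$$
By the third claim and its mirror image, the left-hand side is at most $2+\alpha_++\alpha_-+t_++t_-$. Hence $n\leq 2c-1$, which contradicts $n\geq2c+1$.
\end{proof}

\section{Actions of the additive group}

\begin{proof}[Proof of Theorem~\ref{additive}]
The group $\Aut(X)$ is linear algebraic. In view of Theorem~\ref{main}, we may assume that it contains a subgroup $\exp(tA)$, where $A$ is a non-zero nilpotent endomorphism of $V$. Let $m\geq1$ be such that $A^m\neq0=A^{m+1}$, and let $U$ be the image of $A^m$.

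Let $x\in X$ be such that $y=A^mx\neq0$. The map $t\mapsto\exp(tA)x$ extends to a morphism $\PP^1\to X$ of degree $m$, which sends $\infty$ to $y$. Take a basis $H_1,\dots,H_c$ of $E_x^*\subset V^*$. The Pl\"ucker vector of $E^*$ along this curve is
$$H_1\exp(-tA)\wedge\dots\wedge H_c\exp(-tA).$$
It is a polynomial in $t$ without zeros, so its degree is $em$. This degree is at most $cm$, whence $e\leq c$. If $e<c$, Lemma~\ref{bound} gives $n\leq3c-3$, which is excluded.

So $e=c$. Looking at the leading coefficient, we see that the forms $H_iA^m$ are a basis of $E_y^*$. Equivalently,
$$\hT_x+U=V\qquad\text{and}\qquad \hT_y=(A^m)^{-1}(\hT_x).$$
Since $A^mU=0$, the first equality shows that $A^m$ maps $X$ dominantly to $\PP(U)$. Thus $\PP(U)\subset X$. The second one shows that $\hT_y$ contains $\ker A^m$, for general and hence for all $y\in\PP(U)$. So the spaces $U_y=A^m\hT_y$ form a subbundle of the trivial bundle $U$ on $\PP(U)$, with quotient $E|_{\PP(U)}$. Moreover $U_y=\hT_x\cap U$ if $y=A^mx$.

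All points of the affine space $x+U$ have the same image $y$ under $A^m$. So this space meets $X$ transversally, and the intersection has the constant tangent space $U_y$. Hence $x+U_y\subset X$. For $0\neq y'\in U_y$, the line $xy'$ therefore lies in $X$. This gives $x\in\hT_{y'}$, and then $y\in U_{y'}$. Thus the variety
$$W=\{(y,y')\in\PP(U)\times\PP(U): y'\in U_y\},$$
which is empty or irreducible, is symmetric in the two factors. The last paragraph of the proof of Proposition~\ref{propI} now applies to $W$, and shows that $X$ is a quadric.
\end{proof}

\end{document}
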